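\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bA{{\mathbf A}}
\def\bB{{\mathbf B}}
\def\GL{\operatorname{GL}}
\def\Sp{\operatorname{Sp}}
\def\Sym{\operatorname{Sym}}
\def\Ind{\operatorname{Ind}}
\def\Aut{\operatorname{Aut}}
\def\As{\operatorname{As}}
\def\sgn{\operatorname{sgn}}
\def\eps{\varepsilon}
\def\nm{|\cdot|}
\def\tpi{(2\pi\sqrt{-1})}

\title{Deligne's conjecture for all symmetric power $L$-functions of Hilbert modular forms}
\author{Claude}
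\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's conjecture, expressed in terms of Shimura's periods, for all symmetric power $L$-functions of all Hilbert cusp newforms of weights at least $2$, twisted by arbitrary finite order characters. The totally real field is arbitrary, the equivariance is under the whole of $\Aut(\C)$, and central values in weight $2$ are included. For even powers we allow arbitrary Artin twists. We attach periods to non-tempered isobaric representations of $\GL_n$ and prove the rationality of the Rankin--Selberg integral of two Eisenstein classes. A non-vanishing theorem and the automorphy of an auxiliary tensor product then turn the Clebsch--Gordan formula into a recursion for periods.
\end{abstract}

\maketitle

\section{Introduction}

Deligne's conjecture \cite{De2} predicts that the critical values of the symmetric $n$-th power $L$-function of a modular form are algebraic multiples of explicit monomials in the periods of the form. The cases $n=1,2,3$ go back to Shimura, Sturm, and Garrett--Harris, and Morimoto \cite{Mo} obtained results for $n=4,6$. For a Hilbert modular form of weights $\kappa_v$ over a totally real field $F$, Chen \cite[Theorem 1.3]{Ch1} proved the case $n=6$ when $F\cap\Q(\zeta_5)=\Q$ and all $\kappa_v\geq6$. The equivariance there is under $\Aut(\C/F^{\rm Gal})$, and under $\Aut(\C)$ for parallel weights. In \cite{Ch2} he proved the conjecture for all $n$ when $F=\Q$ and $\kappa\geq5$.

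These proofs divide by auxiliary $L$-values, and the weight conditions keep those values away from the centre. If some $\kappa_v$ equals $2$ and $n$ is odd, the only critical point is the central one. The auxiliary values are then central too, and may vanish. The same difficulty accounts for the non-vanishing hypothesis in the work of Grobner, Harris, and Lin \cite{GHLi}. Our aim is to overcome it and prove the conjecture with no restriction on $n$, on $F$, or on the weights $\kappa_v\geq 2$.

\subsection{Main result}
Let $F$ be a totally real field of degree $d$ and discriminant $D_F$, and let $S_\infty$ be its set of real places. Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$, with weights $\kappa_v\geq2$ and central character $\omega_\Pi$, where $|\omega_\Pi|=\nm^{\sf w}$. We write $a\sim b$ if, for every $\sigma\in\Aut(\C)$, the number $\sigma(a/b)$ is the same quotient formed from the $\sigma$-conjugate data.

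For $\eps\in\{\pm1\}^{S_\infty}$ there is a period $c^\eps(\Pi)\neq0$ such that
\begin{equation}\label{E:Shimura}
L^{(\infty)}(m+\tfrac12,\Pi\otimes\chi)\sim\tpi^{dm}\,G(\chi)\,c^{\eps}(\Pi),\qquad \eps=(-1)^m\sgn(\chi),
\end{equation}
for all finite order Hecke characters $\chi$ and critical points $m+\frac12$ (\cite{Sh}, \cite{RT}). Here $G(\chi)$ is the Gauss sum. By Rohrlich's theorem \cite{Ro}, this determines $c^\eps(\Pi)$ up to $\sim$. Write $\pm$ for the two parallel signatures and put $\delta(\Pi)=\tpi^{d(1+{\sf w})}G(\omega_\Pi)$. For $n=2r+1$ and any $\eps$, put $d^\eps=r+1$ and
\[
c^\eps(\Pi,\Sym^n)=\delta(\Pi)^{r(r+1)/2}\,c^\eps(\Pi)^{(r+1)(r+2)/2}\,c^{-\eps}(\Pi)^{r(r+1)/2}.
\]
For $n=2r$, critical points exist only for parallel signatures. Put $d^+=r+1$, $d^-=r$, and
\[
c^\pm(\Pi,\Sym^n)=|D_F|^{d^\pm/2}\,\delta(\Pi)^{r(r\pm1)/2}\,\big(c^+(\Pi)c^-(\Pi)\big)^{r(r+1)/2}.
\]

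\begin{conj}[Deligne]\label{C:main}
Let $\chi$ be a finite order Hecke character of $F$. Let $m\in\Z$ be such that $m+\frac n2$ is critical for $L(s,\Pi,\Sym^n\otimes\chi)$, and put $\eps=(-1)^m\sgn(\chi)$. Then
\[
L^{(\infty)}(m+\tfrac n2,\Pi,\Sym^n\otimes\chi)\sim\big(\tpi^{dm}G(\chi)\big)^{d^\eps}\,c^\eps(\Pi,\Sym^n).
\]
\end{conj}

\begin{thm}\label{T:main}
Conjecture \ref{C:main} holds for all $F$, all $\Pi$, and all $n\geq1$.
\end{thm}

In particular, it holds for the central values of all odd symmetric powers of a modular elliptic curve over any totally real field.

\begin{cor}\label{C:Artin}
Let $\varrho$ be an Artin representation of $F$ in which complex conjugation at each $v\in S_\infty$ acts by a scalar $\sgn(\varrho)_v$. Let $m+\frac n2$ be a non-central critical point and put $\eps=(-1)^m\sgn(\varrho)$. Then
\[
L^{(\infty)}(m+\tfrac n2,\Pi,\Sym^n\otimes\varrho)\sim G(\det\varrho)^{d^\eps}\big(\tpi^{dm\,d^\eps}c^\eps(\Pi,\Sym^n)\big)^{\dim\varrho}.
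\]
For even $n$, this covers every critical value of every Artin twist.
\end{cor}

\begin{rmk}
Let $\Vert f_\Pi\Vert$ be the Petersson norm used in \cite{Ch1}. The case $n=2$ and Sturm's formula for $L(1,\Pi,\Sym^2\otimes\omega_\Pi^{-1})$, recalled in \cite[\S\,3.2.1]{Ch1}, give
\[
c^+(\Pi)c^-(\Pi)\sim(\sqrt{-1})^{d{\sf w}}\tpi^{\sum_v\kappa_v}\,\delta(\Pi)\,\Vert f_\Pi\Vert.
\]
After this substitution, the case $n=6$ is exactly \cite[Conjecture 1.1]{Ch1}. As in that paper, the periods are automorphic. We do not compare $c^\eps(\Pi)$ with motivic periods. For a motive attached to $\Pi$, Theorem \ref{T:main} reduces the motivic conjecture for all $n$ to the case $n=1$.
\end{rmk}

\subsection{An outline of the proof}
Following Chen \cite{Ch2}, we compare $\Pi$ with a CM form of the same weights by means of cross ratios of Rankin--Selberg $L$-values, so that all archimedean constants cancel. To do this at the centre we need three ingredients.
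\begin{itemize}
\item[(1)] An algebraicity theorem for $\GL_{N+1}\times\GL_N$ in which both factors are Eisenstein and may be non-tempered (Theorem \ref{T:RS}). Versions with a cuspidal first factor are in \cite{Ra}, \cite{GL}, and \cite{Ch2}, following Mahnkopf.
\item[(2)] The existence of a representation $\Sigma$, of large rank and very regular weight, for which finitely many given central values $L(\frac12,\Sigma\times B)$ are all non-zero (Theorem \ref{T:nonvanishing}).
\item[(3)] The automorphy of $\Pi\otimes\Sigma$ over $F$ itself (Theorem \ref{T:tensor}). Potential automorphy would not suffice, since Brauer's theorem may produce $0/0$ at the centre.
\end{itemize}
By (1) and (2), a twist by $\Sigma\otimes\chi$ detects the same period as a twist by $\chi$. By (3), we may tensor the identity $\Sym^n\otimes\Sym^1=\Sym^{n+1}\oplus(\Sym^{n-1}\otimes\det)$ with $\Sigma$. This gives a recursion for periods in which no $L$-value vanishes, and it settles the odd powers.

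For even powers we relate Whittaker periods to Asai $L$-values, an approach taken from \cite{Mo} and \cite{GL}. We then move between twists by Liu's theorem, as in \cite{Ch1}. Theorem \ref{T:main} is deduced in \S\,\ref{S:proof} from the period relations of Theorem \ref{T:relations}, whose proof occupies \S\S\,\ref{S:RS}--\ref{S:relations}.

\subsection{Notation}
Every number attached to automorphic data is viewed as a family indexed by $\sigma\in\Aut(\C)$. Families of non-zero numbers, taken modulo $\sim$, form a group $\mathcal P$. When an odd prime $\ell$ has been fixed, $a\approx b$ means that $a/b$ has $\ell$-power order in $\mathcal P$. If this holds for two different primes, then $a\sim b$.

Gauss sums are normalized as in \cite{Ch1}. Thus $\sigma(G(\chi))={}^\sigma\!\chi(u_\sigma)G({}^\sigma\!\chi)$, where $u_\sigma\in\widehat\Z^\times$ is given by the cyclotomic character. The class of $G(\chi)$ in $\mathcal P$ is therefore multiplicative in $\chi$ and depends only on $\chi|_{\widehat\Z^\times}$.

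We denote by $K$ a CM quadratic extension of $F$, with conjugation $c$ and quadratic character $\omega_K$. The letter $E$ stands for $F$ or $K$. A subscript $K$ denotes base change.

\section{Automorphic periods for $\GL_n$}

\subsection{Points and chains}\label{SS:chains}
Consider the $L$-algebraic cuspidal representations of general linear groups over $E$ that have regular infinitesimal character. The group $\Aut(\C)$ acts on them through their Satake parameters. Let $\mathcal A(E)$ be the set of isobaric sums of those with the following two properties: all conjugates are essentially tempered at every place, and there are associated Galois representations with the expected Hodge--Tate weights. Twists of polarizable representations have these properties \cite{Ca}, and so do their regular inductions from $K$ to $F$. These are the only examples we need.

Let $A\in\mathcal A(E)$, and fix an embedding for each infinite place $v$. On $\C^\times$ the parameter of $A_v$ is a sum of characters $z^a\bar z^b$. We call the pairs $(a,b)\in\Z^2$ the \emph{points} of $A$ at $v$, and the pairs $(\frac12-a,\frac12-b)$ its \emph{dual points}. A pair $(a,b)$ has \emph{position} $x=\frac{a-b}2$ and \emph{level} $y=\frac{a+b}2$. We order pairs by
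\[
(a,b)\succ(a',b')\iff a>a'\text{ and }b<b'\iff x-x'>|y-y'|.
\]
We make the following definitions.
\begin{itemize}
\item $A$ is \emph{pure} if all its points have the same level. Cuspidal representations are pure.
\item $A$ is a \emph{chain} if its points at each place are distinct and totally ordered.
\item $(A,B)$ is \emph{separated} if, at each place, every point of $A$ is comparable with every dual point of $B$.
\item Two separated chains \emph{interlace} if the points of $A$ and the dual points of $B$ alternate at each place.
\end{itemize}
These notions are stable under $\Aut(\C)$, and the last two are symmetric in $A$ and $B$. Put
\[
L(A,B)=L^{(\infty)}(0,A\times B).
\]
If $E=K$, or if one of the ranks is even, the gamma factors show that $0$ is critical exactly when $(A,B)$ is separated.

Suppose that $A,B$ are cuspidal and separated, that $A$ has level $y$, and that the dual points of $B$ have level $y'$. Then $L(A,B)$ is the value at $\frac12+y-y'$ of a unitarily normalized $L$-function. This function is entire, because separation excludes $B=A^\vee\nm^t$. The non-vanishing theorems of Jacquet--Shalika and Shahidi and the functional equation give
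\begin{equation}\label{E:noncentral}
L(A,B)\neq0\quad\text{if }y\neq y'.
\end{equation}

\subsection{Rational structure via Eisenstein cohomology}
Let $A$ be a chain of rank $n$. Order its cuspidal constituents by non-increasing level, and let $I(A)$ be their normalized induction twisted by $|\det|^{(1-n)/2}$. The chain condition makes $I(A)_\infty$ irreducible, generic, and cohomological, with coefficients $V_A$ say. Let $K_\infty$ be the standard maximal compact subgroup, and let $b$ be the lowest degree in which
\[
H^b(A_\infty)=H^b(\mathfrak g,\R_+K_\infty^0;I(A)_\infty\otimes V_A)
\]
is non-zero. Each character $\eps$ of $\pi_0(K_\infty)$ occurs in it at most once. For $E=F$ and $n$ even they all occur. For $E=F$ and $n$ odd exactly one occurs, namely the central character of $I(A)_\infty\otimes V_A$ \cite[\S\,1.1]{JLS}. A two-dimensional summand of the parameter contributes $(-1)^{a-b+1}(-1)^{a+b}=-1$ to this sign, where $(a,b)$ is one of its points. So the sign depends only on $n$ and on the one-dimensional summands. Put $X_n=\GL_n(E)\backslash\GL_n(\A_E)/\R_+K_\infty^0$.

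\begin{lemma}\label{L:Eis}
Eisenstein series identify $I(A)_f\otimes H^b(A_\infty)$ with the generalized eigenspace in $H^b(X_n,V_A)$ for the unramified Hecke eigenvalues of $I(A)$.
\end{lemma}

\begin{proof}
No two constituents of a chain differ by a twist $\nm^t$. Hence the normalizing ratios of $L$-functions are holomorphic at our point, which lies in the closed positive chamber. So are the normalized intertwining operators, and therefore so are the Eisenstein series.

By \cite{FS} and the Jacquet--Shalika classification, the eigenspace is the cohomology of the space spanned by all derivatives of these series. The constant term identifies this space with the induction of the cuspidal datum tensored with $\Sym(\mathfrak a^*)$. Here $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup, modulo that of $\GL_n$. In the formula \cite[III.3.3]{BW} for the cohomology of an induced module, this tensor factor replaces $H^*(\mathfrak a,\C)=\bigwedge^*\mathfrak a^*$ by $H^*(\mathfrak a,\Sym(\mathfrak a^*))=\C$. The lowest degree is unaffected.
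\end{proof}

\subsection{Automorphic periods and period relations}
Fix a Whittaker functional on $I(A)_\infty$ and a generator of the $\eps$-part of $H^b(A_\infty)$, both depending only on $A_\infty$. A function $W$ in the Whittaker model of the standard module $I(A)_f$ then determines a class $[W]\in H^b(X_n,V_A)$. Put
\[
{}^\sigma W(g)=\sigma\big(W({\rm diag}(u_\sigma^{1-n},\dots,u_\sigma^{-1},1)g)\big).
\]
By Lemma \ref{L:Eis}, $\sigma$ carries the classes attached to $A$ to those attached to ${}^\sigma\!A$. The uniqueness of Whittaker functionals therefore gives $p^\eps(A)\in\mathcal P$ such that
\[
\sigma\big([W]/p^\eps(A)\big)=[{}^\sigma W]/p^\eps({}^\sigma\!A).
\]
Over $K$ there is no sign, and we write $p(A)$. For cuspidal $A$ this is the usual Betti--Whittaker period.

\begin{lemma}\label{L:sum}
Let $A_1,A_2\in\mathcal A(K)$ be pure, with $A_{1,\infty}=A_{2,\infty}$. Let $A'$ be such that $A_i\boxplus A'$ is a chain and all levels of $A'$ are below that of $A_i$. Then, for some $j\in\Z$,
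\[
\frac{p(A_1\boxplus A')}{p(A_2\boxplus A')}\sim G(\omega_{A_1}/\omega_{A_2})^j\cdot\frac{p(A_1)}{p(A_2)}\cdot\frac{L(A_1,A'^\vee\nm)}{L(A_2,A'^\vee\nm)}.
\]
\end{lemma}

\begin{proof}
We argue as in \cite{GL} and \cite{Ch2}. Let $n,n'$ be the ranks and let $P$ be the parabolic subgroup of type $(n,n')$. Then $I(A_i\boxplus A')$ is the unnormalized induction of $I(A_i)\otimes I(A')\nm^{-n}$. Take a section $f$ with values in the Whittaker models, and restrict its Eisenstein class to the Borel--Serre face of $P$.

Use Kostant's theorem to project onto the part on which the Levi subgroup has the Hecke eigenvalues of the inducing datum. These operations commute with $\Aut(\C)$, and they remove every summand of the constant term except $f$. Hence the Eisenstein class, divided by $p(A_i)p(A')$ and by a constant depending only on archimedean data, is equivariant in $f$.

The Whittaker function of the Eisenstein series is $L^S(1,A_i\times A'^\vee)^{-1}$ times the Jacquet integrals at the places of a finite set $S$. At finite places these integrals are finite sums, equivariant up to values of the central characters at $u_\sigma$. The Euler factors at these places are non-zero and equivariant. The archimedean constants and $p(A')$ cancel in the quotient.
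\end{proof}

\section{Proof of main result}\label{S:proof}

Put $M=\Pi\otimes\nm^{1/2}$, which is $L$-algebraic, and let $\lambda$ be its central character. Put $S_n=\Sym^nM$. It is automorphic, and cuspidal if $\Pi$ is not CM, by Newton and Thorne \cite{NT3}.

From now on $\chi=\chi_0\nm^m$ denotes an algebraic Hecke character, with $\chi_0$ of finite order. We put $\eps(\chi)=(-1)^m\sgn(\chi_0)$, so that $\eps(\lambda)=\eps(\omega_K)=-$. The value in Conjecture \ref{C:main} for $(\chi_0,m)$ is $L(S_n,\chi)$.

\subsection{CM forms}

\begin{lemma}\label{L:CM}
Conjecture \ref{C:main} holds if $\Pi$ is CM.
\end{lemma}

\begin{proof}
The motive of $S_n\otimes\chi$ is a sum of motives induced from Hecke characters of a CM field, together with a Hecke character of $F$ if $n$ is even. Deligne's motivic conjecture holds for these, by Blasius \cite{Bl} and by Siegel--Klingen.

The period of a restriction of scalars from $F$ is $|D_F|^{d^\eps/2}$ times the product of the periods at the real places \cite[Proposition 2.2]{Yo}. At each place, the periods of the symmetric power are given by \cite[Proposition 7.7]{De2}. The case $n=1$ identifies $c^\eps(\Pi)$ with the motivic period, and substitution gives the stated formulas.
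\end{proof}

\begin{lemma}\label{L:Katz}
Let $L$ be a CM field and let $\ell$ be an odd prime that splits completely in $L$. Let $\Gamma_L$ be the Galois group of the compositum of the cyclotomic and the anticyclotomic $\Z_\ell$-extensions of $L$. Let $\vartheta$ be an algebraic Hecke character of $L$ for which $0$ is critical. Then the finite order characters $\xi$ of $\Gamma_L$ with $L(0,\vartheta\xi)=0$ are all zeros of one non-zero element of the Iwasawa algebra.
\end{lemma}

\begin{proof}
Twist the Katz measure \cite{Ka}, \cite{HT} for the CM type of $\vartheta$ by $\vartheta$, and push it forward to $\Gamma_L$. Its value at $\xi$ is a multiple of $L(0,\vartheta\xi)$. It is non-zero, since it also interpolates non-central critical values, at algebraic characters of $\Gamma_L$ that are highly ramified above $\ell$.
\end{proof}

A non-zero element of an Iwasawa algebra cannot vanish at all finite order characters, and it remains non-zero after pullback by an isogeny. So finitely many such non-vanishing conditions can be met at once.

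\subsection{Period relations for symmetric powers}
Assume from now on that $\Pi$ is not CM. Fix $K$ and an odd prime $\ell$ that splits completely in $K$. Choose a Hecke character $\vartheta$ of $K$ such that $M^\circ=\Ind_K^F\vartheta$ has the same archimedean components and the same central character as $M$. We use the embeddings of $K$ at which $\vartheta$ has positive position. Put $S_n^\circ=\Sym^nM^\circ$, and let $u^\eps$ be the quotient of $c^\eps(\Pi)$ by the corresponding period of $M^\circ$.

Let $\nu$ be a Hecke character of $F$ of $\ell$-power order. Consider the following condition.
\begin{itemize}
\item[(N)] For every $\chi$ critical for $M$, there is $\chi'$ with $\chi'_\infty=\chi_\infty$ and $L(M,\chi')L(M^\circ,\chi'\nu)\neq0$.
\end{itemize}
Only finitely many $\chi_\infty$ occur. We can therefore arrange (N) as follows. Choose the $\chi'$ with $L(M,\chi')\ne0$ by \cite{Ro}. Then use Lemma \ref{L:Katz} to choose an anticyclotomic twist of $\vartheta$ and a cyclotomic $\nu$. The twist does not change the central character of $M^\circ$. Given an odd $n$ and a $\chi$ critical for $S_n$, we can also arrange $L(S_n^\circ,\chi\nu)\neq0$. Indeed, this is a product of Hecke $L$-values for the characters $\vartheta^i(\vartheta^c)^{n-i}(\chi\nu)_K$, where $i\neq n-i$.

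\begin{thm}\label{T:relations}
Assume {\rm (N)}.
\begin{itemize}
\item[(1)] For every $n\geq1$ and every algebraic Hecke character $\eta$ of $K$,
\[
p(S_{n,K}\otimes\eta)/p(S^\circ_{n,K}\otimes\eta)\approx(u^+u^-)^{n(n+1)(n+2)/6}.
\]
\item[(2)] Let $n=2r+1$, let $\chi$ be critical for $S_n$, and put $\eps=\eps(\chi)$. If both values are non-zero, then
\[
L(S_n,\chi)/L(S_n^\circ,\chi\nu)\approx(u^\eps)^{(r+1)(r+2)/2}(u^{-\eps})^{r(r+1)/2}.
\]
\end{itemize}
\end{thm}

\begin{proof}
See \S\,\ref{S:relations}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\subsubsection{Case of odd $n$}
If $L(S_n,\chi)=0$, then all its conjugates vanish by Proposition \ref{P:cross}-(1), and we are done. Otherwise choose $\vartheta$ and $\nu$ as above. Since $G(\nu)\approx1$, Theorem \ref{T:relations}-(2) and Lemma \ref{L:CM} give the conjectured relation with $\approx$ in place of $\sim$. This relation no longer involves $\vartheta$ or $\nu$. Using two primes $\ell$, we obtain it with $\sim$.

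\subsubsection{Asai $L$-values}
Choose an algebraic Hecke character $\eta$ of $K$ with $\eta\eta^c=(\lambda^{-1}\nm)_K$. Put $A=S_{n,K}\otimes\eta^n$ and $A^\circ=S^\circ_{n,K}\otimes\eta^n$. Then $I(A)$ and $I(A^\circ)$ are conjugate self-dual, and $A$ is cuspidal. For a representation of this kind, let $\As(A)$ be the finite part of $L(1,I(A),{\rm As}^{(-1)^{n+1}})$, which is finite and non-zero. Decomposing $\Sym^2S_n$ and $\bigwedge^2S_n$ gives
\begin{equation}\label{E:Asai}
\As(A)=\prod_{r=0}^nL(S_{2r},\chi_r),\qquad\chi_r=\lambda^{-r}\omega_K^{r+1}\nm,
\end{equation}
and likewise for $A^\circ$. All the factors are critical, and $\eps(\chi_r)=+$.

\begin{lemma}\label{L:Asai}
We have $\As(A)/\As(A^\circ)\sim p(A)/p(A^\circ)$.
\end{lemma}

\begin{proof}
For cuspidal representations of this kind, the class of $\As/p$ in $\mathcal P$ depends only on the archimedean component. This is \cite[Theorem 7.1]{GHLa}, whose archimedean hypothesis was proved by Sun \cite{Su}. Since $A^\circ$ is not cuspidal, we insert a cuspidal CM representation, as in \cite{GL}.

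Let $L$ be the compositum of $K$ with a totally real cyclic extension of $F$ of degree $n+1$. Choose a Hecke character $\Psi$ of $L$ with $\Psi\Psi^c=\nm^n$ such that $A^\bullet=\Ind_L^K\Psi$ satisfies $A^\bullet_\infty=A_\infty$. By regularity $A^\bullet$ is cuspidal. It suffices to prove the lemma with $A^\bullet$ in place of $A$.

Choose a sum $B=\eta_1\boxplus\dots\boxplus\eta_n$ of characters that interlaces with $A$. Apply Lemma \ref{L:Katz} at a prime that splits completely in $L$. After twisting the $\eta_i$, and twisting $\Psi$ by an anticyclotomic character, we have $L(A^\bullet,B)L(A^\circ,B)\neq0$. Theorem \ref{T:RS} gives
\[
p(A^\bullet)/p(A^\circ)\sim L(A^\bullet,B)/L(A^\circ,B).
\]
These two $L$-values, as well as $\As(A^\bullet)$ and $\As(A^\circ)$, are products of critical Hecke $L$-values of CM and totally real fields. As in Lemma \ref{L:CM}, we may replace them by Deligne's periods.

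For a critical motive $X$ over $\Q$ we have $c^+(X)=\delta(X)c'(X)$, where $c'(X)$ is the determinant of the comparison map $F^0X_{\rm dR}\otimes\C\to(X_B/X_B^+)\otimes\C$. The factors $\delta(X)$ agree for $A^\bullet$ and $A^\circ$, because their central characters agree on $\A_F^\times$.

For the motive of either representation, choose a Betti basis and a de Rham basis adapted to the Hodge flag. Then $c'(X)$ is a polynomial in the period matrices $Y_\iota,Y_{\bar\iota}\in\GL_{n+1}(\C)$ at the places $\{\iota,\bar\iota\}$ of $K$, and it is the same polynomial for $A^\bullet$ and $A^\circ$. At each place it is semi-invariant under the Borel subgroups fixing the two Hodge flags, and under the diagonal $\GL_{n+1}$ on the Betti side. We compute the characters in terms of the diagonal entries $t_j,\bar t_j$ and the determinant.
\begin{itemize}
\item For the twist by $\eta_i$, the space $F^0$ consists of flag members of dimensions $i$ and $n+1-i$, and the Betti quotient is the standard representation. The product over $i$ has character ${\det}^n\prod_j(t_j\bar t_j)^{n+1-j}$.
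\item For the Asai motive, $F^0$ is spanned by the $e_j\otimes\bar e_k$ with $j+k\leq n+1$, and the Betti quotient is $\bigwedge^2$. The character is the same.
\end{itemize}
The three groups together have an open orbit on pairs $(Y_\iota,Y_{\bar\iota})$. So the two polynomials are proportional, and the constant cancels between $A^\bullet$ and $A^\circ$.
\end{proof}

Combine Lemma \ref{L:Asai} with Theorem \ref{T:relations}-(1), and divide \eqref{E:Asai} for $n=r$ by \eqref{E:Asai} for $n=r-1$. We find
\[
L(S_{2r},\chi_r)/L(S_{2r}^\circ,\chi_r)\approx(u^+u^-)^{r(r+1)/2}.
\]
By Lemma \ref{L:CM} and the use of two primes $\ell$, Conjecture \ref{C:main} holds for $L(S_{2r},\chi_r)$, over every $F$.

\subsubsection{Case of even $n$, with $\eps=+$ and $F\neq\Q$}
The representation $S_{2r}\otimes\lambda^{-r}$ is self-dual and cuspidal, with trivial central character. By the results of Arthur and Patrikis, it is the standard lift of an algebraic cuspidal representation of ${\rm GSp}_{2r}(\A_F)$ with holomorphic discrete series at infinity. This is \cite[Proposition 3.5]{Ch1}, whose proof uses only the properties just listed.

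For such a representation, Liu's theorem \cite{Li}, in the form \cite[Theorem 3.2]{Ch1}, states that the class of
\[
L^S(m,{\rm std}\otimes\chi_0)\big/\big(\tpi^{dm}G(\chi_0)\big)^{r+1}
\]
is independent of the finite order character $\chi_0$ and of the critical point $m\geq1$. These are the critical values with $\eps=+$. They are non-zero, and the omitted Euler factors are non-zero and equivariant. So the conjecture for $\chi_r$ implies it for all of them.

\subsubsection{Case of even $n$, with $\eps=+$ and $F=\Q$}
The conjecture is known for $L(S_2,\chi_1)$. The assertion is therefore equivalent to
\begin{equation}\label{E:Q}
L(S_{2r},\chi)/L(S^\circ_{2r},\chi)\sim\big(L(S_2,\chi_1)/L(S_2^\circ,\chi_1)\big)^{r(r+1)/2}.
\end{equation}
Let $q$ be prime and let $L/\Q$ be totally real with Galois group $(\Z/q)^2$. Let $L_0,\dots,L_q$ be its subfields of degree $q$. Each of the four values satisfies $L(X)^qL(X_L)=\prod_iL(X_{L_i})$. Since \eqref{E:Q} holds over $L$ and the $L_i$, its $q$-th power holds over $\Q$. Take $q=2$ and $q=3$.

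\subsubsection{Case of even $n$, with $\eps=-$}
The functional equation relates $L(S_{2r},\chi)/L(S^\circ_{2r},\chi)$ to the same quotient for $\chi^{-1}\lambda^{-2r}\nm$, a character of sign $+$. The archimedean factors cancel. The quotient of the finite $\varepsilon$-factors is $\sim1$, because the two representations have the same rank and determinant \cite[\S\,5]{De2}. So our quotient is $\sim(u^+u^-)^{r(r+1)/2}$, and Lemma \ref{L:CM} finishes the proof of Theorem \ref{T:main}.\qed

\subsection{Proof of Corollary \ref{C:Artin}}
Let $\chi_0$ be a character of order at most $2$ with signature $\sgn(\varrho)$. Then $\varrho\otimes\chi_0$ factors through a totally real Galois extension $L/F$. By \cite[Theorem 5.4.1]{BLGGT}, we may enlarge $L$ so that $\Pi$ has a base change to $L$. It then has one to every intermediate field over which $L$ is solvable.

By Brauer's theorem and \cite[Proposition 1.5]{De1}, we have
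\[
\varrho\otimes\chi_0-(\dim\varrho)\cdot1=\sum_in_i\Ind_{L_i}^F(\xi_i-1),
\]
where the $\xi_i$ are characters of nilpotent groups ${\rm Gal}(L/L_i)$. Put $\chi=\chi_0\nm^m$. Non-central critical values are finite and non-zero, so Theorem \ref{T:main} over $L_i$ gives
\[
L(S_{n,L_i},\chi_{L_i}\xi_i)/L(S_{n,L_i},\chi_{L_i})\sim G(\xi_i)^{d^\eps}.
\]
Since $\prod_i\xi_i^{n_i}|_{\A_F^\times}=\det(\varrho\otimes\chi_0)$, the formula follows from Theorem \ref{T:main} over $F$. For even $n$, criticality forces all complex conjugations to act by one scalar, and the centre is never critical.\qed

\section{Algebraicity for Rankin--Selberg $L$-functions}\label{S:RS}

\subsection{Cohomological interpretation of the integral of two Eisenstein series}

\begin{thm}\label{T:RS}
Let $\bA,\bB\in\mathcal A(E)$ be interlacing chains of ranks $N+1$ and $N$. Then
\[
L(\bA,\bB)\sim c_\infty\cdot G(\omega_\bB)\cdot p^\eps(\bA)\cdot p^{\eps'}(\bB),
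\]
where $c_\infty\in\mathcal P$ depends only on $\bA_\infty$ and $\bB_\infty$. For $E=F$, the signs depend only on $N$ and on the one-dimensional summands of the archimedean parameters.
\end{thm}

\begin{proof}
Let $H=\GL_N\subset G=\GL_{N+1}$. For a subspace $U$, let $N_U$ be the unipotent radical of its stabilizer. We use local vectors at two places to kill every constant term that $H$ meets, much as in proofs of converse theorems.

\emph{Step 1: two places.} There are infinitely many unramified places $u$ at which $L_u(0,\bA\times\bB)$ is finite. Indeed, by temperedness a pole can only come from the weight $0$ part of the associated Galois representation. If almost all Frobenius elements had the eigenvalue $1$ on that part, so would its Zariski closure, and hence so would its Hodge--Tate cocharacter. This would produce the Hodge type $(0,0)$, contradicting separation. Fix such a $u$. In the same way, fix an unramified $u'\neq u$ at which $L_{u'}(1,\bA^\vee\times\bB^\vee)$ is finite.

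\emph{Step 2: local vectors.} At $u$ take Howe vectors of a large level $m$ in both Whittaker models \cite{Ba}. The one for $\bA$ is an eigenvector of a compact open group $J_u$, with character $\tau_u$. After conjugation by a diagonal element of $H(E_u)$, these are
\[
J_u=1+\varpi^m{\rm M}_{N+1}(\mathcal O_u),\qquad\tau_u(1+X)=\psi(\varpi^{-2m}{\rm tr}(\xi X)),
\]
where $\psi$ is the unramified additive character, $\xi e_i=e_{i+1}$ for $i\leq N$, and $\xi e_{N+1}=0$. On $H(E_u)$ the Howe vector is supported on $J_u\cap H$ modulo the upper unipotent group. So the local zeta integral is a non-zero constant.

If $\tau_u$ is trivial on $J_u\cap N_U$, then the reduction of $U$ modulo $\varpi$ is $\xi$-stable. If $U\ne0$, that reduction contains $e_{N+1}$. Hence
\begin{equation}\label{E:u}
\tau_u|_{J_u\cap N_U}\neq1\quad\text{for all }0\neq U\subset E_u^N.
\end{equation}
At $u'$ take the images under $g\mapsto{}^tg^{-1}$ of Howe vectors of the dual models. Then
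\begin{equation}\label{E:u'}
\tau_{u'}|_{J_{u'}\cap N_U}\neq1\quad\text{for all proper subspaces }U\ni e_{N+1}.
\end{equation}
By Step 1 and the local functional equation, the zeta integrals at $u$ and $u'$, divided by the $L$-factors, are non-zero at our point. At the other finite places choose vectors with the same property, which is possible for standard modules \cite{JPSS}. Put $J=J_u\times J_{u'}$ and $\tau=\tau_u\tau_{u'}$.

\emph{Step 3: decay.} Let $\phi$ be a $(J,\tau)$-eigenfunction on $G(E)\backslash G(\A_E)$ of uniform moderate growth. We claim that $\phi|_H$ is rapidly decreasing. A Siegel set of $H$ is covered by Siegel sets of $G$ for the $N+1$ flags obtained by inserting $e_{N+1}$ into the standard flag of $E^N$. Every proper member $U$ of these flags either lies in $E^N$ or contains $e_{N+1}$, and both conditions are $H$-invariant. By \eqref{E:u} and \eqref{E:u'}, the constant term of $\phi$ along $N_U$ vanishes on $H(\A_E)$. The claim follows from the approximation of $\phi$ by its constant term in the direction of the largest simple root.

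\emph{Step 4: a class with compact support.} Work at a neat level that is normalized by $J$ and on which $\tau$ is trivial. Let $\overline X$ be the Borel--Serre compactification of $X_{N+1}$. Components of its faces are indexed by pairs $(Q,g)$, where $Q$ is a rational parabolic subgroup and $g\in G(\A_{E,f})$. Let $Z$ be the union of those for which $\tau$ is non-trivial on $J\cap g^{-1}N_Qg$. It is closed and $J$-stable.

The group $J\cap g^{-1}N_Qg$ acts trivially on the base of the nilmanifold fibration of the face, and on the cohomology $H^*(\mathfrak n_Q,V_\bA)$ of the fibre. Hence $H^*(Z,V_\bA)$ has no $\tau$-part. Put $Y=H(E)\backslash H(\A_E)/K^0_{H,\infty}$. By the description of Siegel sets in Step 3, the map $Y\to\overline X\smallsetminus Z$ is proper. We obtain an $\Aut(\C)$-equivariant map
\begin{equation}\label{E:res}
H^b(X_{N+1},V_\bA)^\tau\simeq H^b(\overline X,Z;V_\bA)^\tau\longrightarrow H_c^b(Y,V_\bA).
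\end{equation}
Interlacing gives an $H$-invariant pairing between $V_\bA$ and the coefficients of $I(\bB)|\det|^{N-1}$. The two lowest degrees add up to $\dim Y$. So Poincar\'e duality pairs the image of our class for $\bA$ with our class for $\bB$, equivariantly under $\Aut(\C)$.

\emph{Step 5: the pairing is an integral.} Let $\Omega$ and $\Omega'$ be the two Eisenstein differential forms, the second including the factor $|\det|^{N-1}$. Forms of moderate growth give a fine resolution on $\overline X$ \cite{Bo}. So $\Omega=\Omega_0+d\beta$, where $\Omega_0$ vanishes near $Z$, the form $\beta$ has moderate growth, and both are $\tau$-eigenforms.

By Kuga's lemma $\Omega$ is harmonic. Apply $f(\sqrt\Delta)$, where $f$ is an even Paley--Wiener function with $f(0)=1$. This operator has a smooth kernel supported within bounded distance of the diagonal. It commutes with $d$, fixes $\Omega$, and preserves vanishing near $Z$. We may thus assume that $\beta$ has uniform moderate growth. By Step 3 and Stokes' theorem, the pairing is
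\[
\int_Y\Omega_0\wedge\Omega'=\int_Y\Omega\wedge\Omega'.
\]

\emph{Step 6: unfolding.} The last integral is a finite sum of values at $s=N-1$ of the entire functions
\[
\int_{H(E)\backslash H(\A_E)}\phi(h)\phi'(h)|\det h|^s\,dh.
\]
By \eqref{E:u}, $\phi$ is cuspidal on the mirabolic subgroup, so it has the usual Whittaker expansion there. The integrals therefore unfold for large ${\rm Re}(s)$. By analytic continuation, the pairing is the product of $L(\bA,\bB)$, the normalized finite zeta integrals, and an archimedean constant.

Up to finite non-zero gamma factors, that constant is the archimedean modular symbol. Jin, Liu, and Sun \cite[Theorem 1.6]{JLS} prove that it is non-zero for every balanced pair of generic cohomological representations, provided the signs match the orientation character. The sign of the odd rank representation therefore fixes $\eps$ and $\eps'$. The finite integrals are non-zero by Step 2. They are equivariant up to the value of $\omega_\bB$ at $u_\sigma$ (cf.\,\cite{Ra}), which produces the Gauss sum.
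\end{proof}

\subsection{Simultaneous non-vanishing}
The next result comes from inserting a Poincar\'e series into an integral representation. Poincar\'e series are used to globalize distinguished representations in \cite{PSP}.

\begin{thm}\label{T:nonvanishing}
Let $\mathcal B$ be a finite set of everywhere tempered unitary cuspidal representations of general linear groups over $E$, and let $k$ be at least the sum of their ranks. If $E=F$, fix also a finite place $w$ and an irreducible parameter $\varphi:W_{F_w}\to{\rm SO}_{2k+1}(\C)$. There are a constant $C$ and a finite order character $\xi$, trivial at infinity, such that in each of the following situations there is $\Sigma$ with
\[
L(\tfrac12,(\Sigma\otimes\xi)\times B)\neq0\quad\text{for all }B\in\mathcal B.
\]
\begin{itemize}
\item[(1)] $E=K$, and at each infinite place we prescribe $2k$ positions in $\frac12+\Z$ at mutual distances $>C$. Then $\Sigma$ is an isobaric sum of conjugate self-dual cuspidal representations, with these positions.
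\item[(2)] $E=F$, and at each infinite place we prescribe integral positions $0,\pm x_1,\dots,\pm x_k$ at mutual distances $>C$. Then $\Sigma$ is self-dual and cuspidal with trivial central character, and has these positions and the parameter $\varphi$ at $w$.
\end{itemize}
\end{thm}

By twisting $\mathcal B$ and $\Sigma$ with a Hecke character, we may use (1) for either parity of positions and for any level.

\begin{proof}
Add characters to $\mathcal B$ so that the ranks sum to $k$. Let $G$ be the quasi-split group ${\rm U}(k,k)$ in case (1), and $\Sp_{2k}$ in case (2). Let $\theta$ be a theta series on the Jacobi group of $G$. Let $\mathcal E_s$ be a Siegel Eisenstein series on $G$, or on its metaplectic cover, induced from $\pi=\boxplus_{B}B\otimes\xi$. We include in the inducing datum the twist that cancels the character of the Weil representation.

For $\phi$ in a cuspidal representation $\varsigma$ of $G$, the integral of $\phi\,\theta\,\mathcal E_s$ vanishes unless $\varsigma$ is globally generic, and in that case
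\begin{equation}\label{E:FJ}
\int_{G(F)\backslash G(\A_F)}\phi\,\theta\,\mathcal E_s=\frac{L^S(s,\varsigma\times\pi)}{L^S(2s,\pi,\rho)}\prod_{v\in S}\int_{N\backslash G(F_v)}W_v(g)\Psi_{x_v,s}(g)\,dg
\end{equation}
(\cite[Part B]{GPS}, \cite{Wa}, \cite[Chapter 3]{GRS}). Here $\rho$ is an Asai representation or the symmetric square, $N$ is maximal unipotent, and $W_v$ is a Whittaker function of $\varsigma_v$. The vector $x_v=\Phi\otimes f$ consists of a Schwartz function and a section. The function $\Psi_{x_v,s}(g)$ is $(\omega(g)\Phi)(e_k)$ times the Whittaker functional of $f_s(g)$, where $\omega$ is the Weil representation.

For tempered data, the local integrand on the torus, multiplied by the Iwasawa measure, is $O(|\det a|^{{\rm Re}(s)})$ up to logarithms. It decays rapidly when a simple root is large. So the local integrals converge for ${\rm Re}(s)>0$. The same estimate shows that $\Psi_{x_v}=\Psi_{x_v,1/2}$ is square-integrable modulo $N$.

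The point $s=\frac12$ lies on the unitary axis. Take $\xi$ so ramified at one place that the cuspidal support of $\mathcal E=\mathcal E_{1/2}$ has trivial stabilizer in the Weyl group. By the constant term, $f\mapsto\mathcal E$ is then injective.

Let $T$ be $S_\infty$ in case (1) and $S_\infty\cup\{w\}$ in case (2). For $v\in S_\infty$, let $\varsigma_v$ be the generic discrete series with the prescribed parameter. Let $\varsigma_w$ be the generic supercuspidal descent of $\varphi$ \cite{JS}. For $v\in T$ the local integral at $\frac12$ is not identically zero. To see this, localize $f$ at the identity of the flag variety and $\Phi$ at $e_k$. This reduces the integral to the mirabolic subgroup of $\GL_k$, where the Kirillov model of $\pi_v$ contains all smooth functions of compact support.

Thus some $\Psi_{x}$, with $x=\otimes_{v\in T}x_v$, has non-zero projection to the discrete summand $\otimes_{v\in T}\overline{\varsigma_v}$ of the Whittaker $L^2$-space. Choose a $K_\infty$-finite matrix coefficient $m$ of $\otimes_{v\in T}\varsigma_v$ that does not annihilate this projection.

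The maps $x\mapsto\Psi_x$ and $x\mapsto\theta\otimes\mathcal E$ are continuous on a Sobolev completion of fixed order, on which the group acts with growth of a fixed exponent. If $C$ is large, $m$ decays faster than this growth \cite{TV}. So $m$ acts diagonally on the completion, and $m\cdot x\neq0$. The second map is still injective there: its kernel is closed and invariant under the product of the two groups, and contains no non-zero smooth vector. Hence
\[
(g_1,g_2)\longmapsto\int_{G(F_T)}m(g)\,\theta(g_1g)\,\mathcal E(g_2g)\,dg
\]
is not the zero function. By weak approximation it is non-zero at a point whose $T$-components are trivial. After translating the data outside $T$, it is non-zero at $(1,1)$.

Let $\phi$ be the Poincar\'e series of $m$ times the characteristic function of a small compact open subgroup outside $T$. It is a cusp form, and its irreducible constituents have the components $\varsigma_v$ for $v\in T$. Unfolding gives $\int\phi\,\theta\,\mathcal E\neq0$. The denominator in \eqref{E:FJ} does not vanish at $s=\frac12$, by Shahidi's theorem. So some constituent $\varsigma$ is generic and makes the right side of \eqref{E:FJ} non-zero at $\frac12$.

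Let $\Sigma$ be its strong functorial lift (\cite{CKPSS}, \cite{KK}, \cite{GRS}). It is tempered by \cite{Ca}, and hence so is $\varsigma$. The local integrals are therefore holomorphic at $\frac12$, and $L(\frac12,\Sigma\times\pi)\neq0$. In case (2), $\Sigma$ is cuspidal because $\varphi$ is irreducible.
\end{proof}

\subsection{Cross ratios}
Over $\Q$ and under regularity conditions, the following formula is Chen's theorem \cite{Ch2}.

\begin{prop}\label{P:cross}
Let $A_1,A_2,B_1,B_2\in\mathcal A(E)$ be chains with $A_{1,\infty}=A_{2,\infty}$ and $B_{1,\infty}=B_{2,\infty}$, such that $(A_i,B_j)$ is separated. If $E=F$, assume that the ranks of $A_i$ and $B_j$ have opposite parity.
\begin{itemize}
\item[(1)] The vanishing of $L(A_1,B_1)$ is invariant under $\Aut(\C)$.
\item[(2)] If the four values are non-zero, then $L(A_1,B_1)L(A_2,B_2)\sim L(A_1,B_2)L(A_2,B_1)$.
\end{itemize}
\end{prop}

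\begin{proof}
We construct $A',B'$ such that $A_i\boxplus A'$ and $B_j\boxplus B'$ interlace, the first having the larger rank, and such that all of $L(A_i,B')$, $L(A',B_j)$, $L(A',B')$ are non-zero. Both assertions then follow from Theorem \ref{T:RS}.

Colour the points on the $A$-side red and the dual points on the $B$-side blue. At each place they are totally ordered. If $E=F$, the configuration is symmetric under $x\mapsto-x$ and has exactly one point at $x=0$. In that case we work in the region $x\geq0$, with representations over $K$ whose positions are all positive, and induce them to $F$.

Suppose that $p\succ p'$ are adjacent original points of the same colour at a place $v$. Then $p-(\frac12,-\frac12)$ lies between them. By Theorem \ref{T:nonvanishing}-(1), add a pure representation of the other colour that has this point at $v$. We place all its other points, at all places, beyond those already present and very far apart. We also require its $L$-values against all existing constituents of the first colour to be non-zero. Theorem \ref{T:nonvanishing} ensures this for the central values, and \eqref{E:noncentral} for the rest. Repeat for every such pair.

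Any two adjacent points of the same colour are now far apart. Fix a red level below all the existing levels and a blue level above them. Using these two levels, insert a point of the other colour midway between each such pair. Then append alternating points at the ends, until both ends are red and the length is the same at all places. The number of new points of each colour is independent of the place, so they are realized by Hecke characters of $K$. All $L$-values involving these characters are non-zero by \eqref{E:noncentral}.
\end{proof}

\subsection{Factorization of ratios}\label{SS:factor}
Let $A_1,A_2$ be pure chains of rank $n$ and level $y$ with $A_{1,\infty}=A_{2,\infty}$. Assume that $\omega_{A_1}/\omega_{A_2}$ has $\ell$-power order on $\A_F^\times$. Call $B$ \emph{good} if $(A_i,B)$ is separated and both $L(A_i,B)$ are non-zero. For good $B$ put
\[
R(B)=L(A_1,B)/L(A_2,B).
\]

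Let $E=K$. At each place the points of $A_i$ determine gaps, numbered $0,\dots,n$ in decreasing order. We call the gaps $0$ and $n$ \emph{outer} and the others \emph{inner}. Fix a bound $c_0$. A good chain $B$ is \emph{$C$-sparse} if:
\begin{itemize}
\item the levels of its dual points are within $c_0$ of $y$;
\item the number $t_i(B)$ of its dual points in the gap $i$ is the same at all places, and is at most $1$ for inner gaps;
\item the positions of two dual points in the same outer gap differ by more than $C$.
\end{itemize}

\begin{prop}\label{P:factor}
There are $C$ and $R_0,\dots,R_n\in\mathcal P$ such that $R(B)\approx\prod_iR_i^{t_i(B)}$ for every $C$-sparse $B$. Moreover,
\[
R_0R_n\approx1,\qquad R_1\cdots R_{n-1}\approx p(A_1)/p(A_2).
\]
\end{prop}

\begin{proof}
Put $P=p(A_1)/p(A_2)$ and fix an integer $y'\leq y-c_0-2$. Call $B$ \emph{full} if it occupies every gap. By Theorem \ref{T:nonvanishing}-(1), any set of inner gaps can be filled by a sparse sum whose remaining dual points are as far away as we like.

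Let $B$ be full and sufficiently sparse. Choose a sum $A'$ of characters of level $y'$ with one point midway between any two consecutive dual points in an outer gap. We take each character in the same outer gap at all places. Then $B$ interlaces with $A_i\boxplus A'$, and $L(A',B)\neq0$ by \eqref{E:noncentral}. Theorem \ref{T:RS} and Lemma \ref{L:sum} give
\begin{equation}\label{E:full}
R(B)\approx P\cdot R(A'^\vee\nm).
\end{equation}
Now add to $A'$ two characters $\eta_+,\eta_-$ of level $y'$ lying beyond the two ends of $B$. The chains still interlace, with the larger and smaller ranks exchanged, so \eqref{E:full} still holds. Hence
\[
R(\eta_+^{-1}\nm)\,R(\eta_-^{-1}\nm)\approx1.
\]
Keep $B$ fixed and vary $\eta_+$ and $\eta_-$ independently. We see that the two factors are constants $R_0$ and $R_n$, up to $\approx$, once the characters are far enough out.

For large $C$, all the characters in \eqref{E:full} are that far out. Put $\widetilde R(B)=R(B)R_0^{-t_0(B)}R_n^{-t_n(B)}$. Then $\widetilde R(B)\approx P$ for every full $C$-sparse $B$.

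Two $C$-sparse chains that occupy the same inner gaps can be made full by adding the same $B'$. So $\widetilde R(B)$ depends only on the set of occupied inner gaps, and it is multiplicative for disjoint sets. Define $R_i$ as its value on $\{i\}$.
\end{proof}

\begin{prop}\label{P:remove}
Let $E=F$ and let $n$ be even. Let $\chi$ be a good character. Let $\Sigma\in\mathcal A(F)$ be pure of level $0$ and rank $2k+1$, with $k$ even and with trivial one-dimensional summands at infinity. If the positions of $\Sigma$ are sufficiently far apart and $\Sigma\otimes\chi$ is good, then $R(\Sigma\otimes\chi)\approx R(\chi)$.
\end{prop}

\begin{proof}
Choose characters $\eta_j$ of $K$ such that $\widetilde B=\chi\boxplus\Ind\eta_1\boxplus\dots\boxplus\Ind\eta_k$ has the same positions as $B=\Sigma\otimes\chi$. We take the level of the $\eta_j$ within $1$ of that of $\chi$, in such a way that $L(A_i,\Ind\eta_j)$ is non-central.

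As in Proposition \ref{P:cross}, fill the empty inner gaps by a representation $B'$. Then insert induced characters $A'$ midway between the outer points and beyond the ends. Because the outer points are far apart, the same $A'$ and $B'$ serve for both $B$ and $\widetilde B$. The sign $\eps$ in Theorem \ref{T:RS} is also the same. Thus
\[
R(B)R(B')\sim p^\eps(A_1\boxplus A')/p^\eps(A_2\boxplus A')\sim R(\widetilde B)R(B').
\]
Apply Proposition \ref{P:factor} to $(A_{1,K},A_{2,K})$. Since $\Ind\eta_j=\Ind\eta_j^c$, each $R(\Ind\eta_j)$ is both $\approx R_0$ and $\approx R_n$. As $k$ is even, their product is $\approx(R_0R_n)^{k/2}\approx1$.
\end{proof}

\section{Automorphy of a tensor product}\label{S:tensor}

\begin{thm}\label{T:tensor}
Let $w_0$ be a place of $F$ above $2$. For every sufficiently large prime $N$, there is an irreducible $\varphi:W_{F_{w_0}}\to{\rm SO}_N(\C)$ with the following property. Let $\Sigma$ be a self-dual regular algebraic cuspidal representation of $\GL_N(\A_F)$ with parameter $\varphi$ at $w_0$, whose positions at each infinite place are more than $\max_v\kappa_v$ apart. Then $M\otimes\Sigma$ is cuspidal automorphic, and is a twist of a regular algebraic polarizable representation.
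\end{thm}

We join $\Pi$ to a CM form by a chain of congruences. Such chains were used for tensor products with level one forms over $\Q$ in \cite{ADP}. The idea of constructing them from the connectedness of a Hecke algebra, in the spirit of Mazur, is due to Dieulefait and Pacetti \cite{DP}. We also use the good dihedral primes of Khare and Wintenberger.

Choose a CM form $\Theta$ of parallel weight $2$ and trivial central character. We require that its CM field is not contained in the field cut out by the finite order part of $\omega_\Pi$. Let $F_0/F$ be a solvable totally real Galois extension, linearly disjoint from the compositum of these two fields, over which $\Pi$ and $\Theta$ are everywhere Iwahori-spherical. Let $N>2[F_0:F]$ be prime.

Let $\varphi$ be induced from a quadratic character of $F_{w_0}(\varpi^{1/N})^\times$ of conductor exponent $2$, twisted so that $\det\varphi=1$. It is orthogonal. Its Swan conductor is $1$, so it is irreducible on inertia. The image of inertia consists of monomial matrices, and is an extension of $\Z/N$ by a non-scalar diagonal $2$-group.

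Let $\Gamma$ be the closed subgroup of inertia generated by its pro-$N$ subgroups. Then $\varphi(\Gamma)$ contains an $N$-cycle and a non-scalar diagonal commutator. Hence
\begin{equation}\label{E:Gamma}
\varphi|_\Gamma\text{ is irreducible, and remains so modulo every }p\nmid2N.
\end{equation}
Note that $\Gamma$ fixes $F_0$, all roots of unity, and every extension unramified above $2$.

Write $r$ for the $p$-adic representations of $\Sigma$, and $r_g$ for those of a Hilbert modular form $g$. Write $\epsilon$ for the cyclotomic character. Call a form $g$ over a solvable totally real extension of $F$ \emph{liftable} if $r\otimes r_g$ is cuspidal automorphic. This does not depend on $p$. The form $\Theta$ is liftable over all such extensions, by automorphic induction.

Let $S$ be a finite set of primes that contains all $p\leq4N+2$ and all primes ramified in $F_0$, $\Pi$, $\Theta$, or $\Sigma$. We take it so large that $r$ is Fontaine--Laffaille for $p\notin S$.

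\subsection{Two lifting lemmas}
Let $F_1/F_0$ be solvable, totally real, and unramified above $2$. Let $g,g'$ be forms over $F_1$, of weights at most $\max_v\kappa_v$, with $\bar r_g\simeq\bar r_{g'}$ modulo $p$.

\begin{lemma}\label{L:large}
Let $p\notin S$. Assume that $\bar r_g$ is irreducible over $F_1(\zeta_p)$ and trivial on $\Gamma$, and that $r_g,r_{g'}$ are potentially diagonalizable above $p$. If $g$ is liftable, so is $g'$.
\end{lemma}

\begin{proof}
By \eqref{E:Gamma}, a submodule of $\bar r\otimes\bar r_g$ over $F_1(\zeta_p)$ has the form $\bar r\otimes U$, with $U$ a submodule of $\bar r_g$. So the tensor product is irreducible. Both lifts are regular, polarizable, and potentially diagonalizable, and $p\geq2(2N+1)$. Apply \cite[Theorem 4.2.1]{BLGGT} over a suitable CM quadratic extension, and descend.
\end{proof}

Potential diagonalizability holds for Fontaine--Laffaille representations and their restrictions \cite[Lemma 1.4.3]{BLGGT}. It also holds for potentially Barsotti--Tate representations \cite[Lemma 4.4.1]{GK}.

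\begin{lemma}\label{L:small}
Let $p$ be any prime, and put $n_0=1+|{\rm im}\,\bar r|$. Assume that:
\begin{itemize}
\item $g,g'$ have parallel weight $2$ and trivial central character;
\item they are supercuspidal above $p$, and are nowhere a twist of Steinberg;
\item the projective image of $\bar r_g$ lies between ${\rm PSL}_2(\mathbb F_{p^a})$ and ${\rm PGL}_2(\mathbb F_{p^a})$, with $p^a>\max(5,2n_0-1)$;
\item $r\otimes r_g$ and $r\otimes r_{g'}$ are irreducible over $F_1(\zeta_{p^\infty})$.
\end{itemize}
If $g$ is liftable, so is $g'$.
\end{lemma}

\begin{proof}
We adapt the method of Newton and Thorne \cite[\S\,2]{NT1}. The forms satisfy the hypotheses there, for the integer $n_0$. Make their preliminary solvable base change, which also provides an everywhere unramified CM extension $K'$ of the new base field. We may assume that $\Sigma$ becomes Iwahori-spherical and that its ramified places split in $K'$. We may also assume that the image of $r\oplus r_g\oplus r_{g'}\oplus\epsilon$ is unchanged over $K'$, since this only requires linear disjointness from one finite extension. Let $\mathcal O$ be a large $p$-adic coefficient ring.

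\emph{The two-dimensional side.} We use the following part of \cite[\S\,2]{NT1} unchanged. There are sets $Q=Q_j$, for $j\geq1$, of a fixed size $q$. They consist of places $v$ split in $K'$ with $q_v\equiv1\bmod p^j$, at which the eigenvalues $\alpha_v,\beta_v$ of $\bar r_g({\rm Frob}_v)$ have a ratio of order at least $n_0$. Let $\Delta_Q=\prod_{v\in Q}\Delta_v$, where $\Delta_v$ is the maximal $p$-quotient of $\mathbb F_{q_v}^\times$. Let $\mathsf R_Q$ be the deformation ring with determinant $\epsilon^{-1}$ and non-ordinary Barsotti--Tate conditions above $p$.

The framed versions of these rings patch to a ring $\mathsf R_\infty$, on which $g$ and $g'$ define points. If $p>2$, its spectrum is irreducible. If $p=2$, its irreducible components are permuted transitively by twisting with sequences of quadratic characters unramified outside $Q_j$.

\emph{The $2N$-dimensional side.} After a Tate twist, $r\otimes r_g$ is conjugate self-dual over $K'$. Let $\mathsf P$ be the ring of conjugate self-dual pseudodeformations of $\bar r\otimes\bar r_g$ that are unramified outside a fixed finite set of split places and semistable with weights in a fixed large interval \cite[\S\,2]{NT2}. Let $x,x'$ be its points defined by $g,g'$. The tangent space at $x$ is the adjoint Bloch--Kato Selmer group. This vanishes by \cite{Th2}, because $r\otimes r_g$ is automorphic and irreducible over $K'(\zeta_{p^\infty})$. So the local ring $\mathsf P_x$ is a field.

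Let $v\in Q$. The ratio $\alpha_v/\beta_v$ has order greater than $|{\rm im}\,\bar r|$, so it is not a ratio of eigenvalues of $\bar r({\rm Frob}_v)$. The residual Frobenius polynomial is therefore a product $f_\alpha f_\beta$ of coprime factors of degree $N$. Hensel's lemma gives a polynomial $e_v$ in a Frobenius lift that projects onto the $\alpha$-part.

Define $\mathsf P_Q$ by allowing ramification at $Q$, adjoining the group $\Delta_Q$, and requiring that the elements
\[
\gamma-[\gamma]e_v-[\gamma]^{-1}(1-e_v),\qquad\gamma\in I_v,
\]
lie in the kernel of the universal pseudorepresentation. Here $[\gamma]$ is the image of $\gamma$ in $\Delta_v$. Modulo the augmentation ideal $\mathfrak a$ of $\mathcal O[\Delta_Q]$, the ring $\mathsf P_Q$ becomes $\mathsf P$. Its number of generators is bounded independently of $j$ \cite[\S\,2]{NT2}. Tensoring the universal deformation with $r$ gives a map $\mathsf P_Q\to\mathsf R_Q$. The condition above $p$ holds as in \cite[Lemma 2.2]{NT1}: each Artinian deformation is a quotient of a crystalline lattice, which we tensor with a lattice in $r$.

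Consider forms of the weight of $r\otimes r_g$ on the definite unitary group of rank $2N$ that is quasi-split at all finite places. Fix a sufficiently small level, Iwahori above $p$, and localize at $\bar r\otimes\bar r_g$. Call the resulting module $H$. To define $H_Q$, take at $v\in Q$ the parahoric subgroup of type $(N,N)$, and in it the kernel of $(a,b)\mapsto\det a/\det b\in\Delta_v$. Then take the summand on which the Hecke operators of the Levi subgroup have residual eigenvalues $(f_\alpha,f_\beta)$ (cf.\,\cite[\S\,5]{Th1}). Since the level is small, $H_Q$ is free over $\mathcal O[\Delta_Q]$.

Let $\pi_v$ be a local component that contributes to $H_Q$. Since $q_v\equiv1\bmod p$ and $f_\alpha,f_\beta$ are coprime, the two halves of its cuspidal support are unlinked. So $\pi_v=\pi_\alpha\times\pi_\beta$, and the relevant part of its Jacquet module is $\pi_\alpha\boxtimes\pi_\beta$. Thus $\pi_\alpha$ and $\pi_\beta$ are twists of unramified representations by the character of $\Delta_v$ and by its inverse, and $\pi_v$ contributes one dimension. By local-global compatibility, $H_Q$ is a $\mathsf P_Q$-module. Moreover $(H_Q/\mathfrak a)[1/p]\simeq H[1/p]$.

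\emph{Patching.} An ultraproduct gives a Noetherian $\mathcal O[[\Z_p^q]]$-algebra $\mathsf P_\infty$ and a map $\mathsf P_\infty\to\mathsf R_\infty$. It also gives a $\mathsf P_\infty$-module $H_\infty$, finite and free over $\mathcal O[[\Z_p^q]]$. We have $\mathsf P_\infty/\mathfrak a=\mathsf P$, and $H_\infty/\mathfrak a$ has the same support as $H$.

The maximal ideal of $\mathsf P_{\infty,x}$ is generated by $\mathfrak a$, hence by $q$ elements. The module $H_{\infty,x}$ is non-zero and has depth at least $q$. So $\mathsf P_{\infty,x}$ is regular and $H_{\infty,x}$ is free over it. The preimage of ${\rm Supp}\,H_\infty$ in ${\rm Spec}\,\mathsf R_\infty$ therefore contains an irreducible component through $g$. For $p=2$, the quadratic twists act compatibly on $\mathsf R_Q$, $\mathsf P_Q$, and $H_Q$, so they preserve this preimage. In all cases the preimage is everything. Hence $x'\in{\rm Supp}(H_\infty/\mathfrak a)={\rm Supp}\,H$, and solvable descent finishes the proof.
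\end{proof}

\subsection{Proof of Theorem \ref{T:tensor}}
We use the existence of lifts of prescribed type (\cite{Ge}, \cite{BLGG}, \cite[Theorem 7.2.1]{Sn}) in the following form. Let $p\geq7$, and let $\bar\rho$ be modular of determinant $\bar\epsilon^{-1}$ and irreducible over $F_1(\zeta_p)$. Suppose that local lifts of determinant $\epsilon^{-1}$ are given at a finite set of places containing the ramified ones and those above $p$, and that they are Barsotti--Tate above $p$. Then $\bar\rho$ comes from a form of parallel weight $2$ and trivial central character that has these inertial types and monodromy, and is unramified elsewhere.

\emph{Step 1: Steinberg components above $S$.} Take a large prime $p_0\notin S$. The totally even character $\bar\epsilon\det\bar r_\Pi$ modulo $p_0$ cuts out an extension $F_0'/F_0$ unramified above $S$. For $p_0$ large, $\bar r_\Pi$ and $\bar r_\Theta$ are irreducible over $F_0'(\zeta_{p_0})$, by \cite{Di} and the choice of $\Theta$. Fix a place $u$ of $F_0'$ not above $S\cup\{p_0\}$.

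Choose a solvable totally real extension $F_1/F_0'$ that preserves this irreducibility, such that:
\begin{itemize}
\item $u$ splits completely, and both $[F_1:\Q]$ and the number of places above $S$ are even;
\item $\bar r_\Pi$ and $\bar r_\Theta$ are trivial at the places above $p_0$;
\item $F_1/F_0'$ is unramified above $S$, and at each $v$ above $S$ both residual representations are unipotent and $q_v\equiv1\bmod p_0$;
\item for each such $v$, the integer $q_v+1$ has a prime factor $t_v\notin S$ with $t_v>q_u+1$.
\end{itemize}
The last two conditions hold when the residue degrees are divisible enough and large enough, the last one by Zsigmondy's theorem. We keep the name $u$ for a place of $F_1$ above it. Modulo $p_0$, the forms $\Pi$ and $\Theta$ are congruent over $F_1$ to weight $2$ forms $g_0$ and $h_0$ that are Steinberg above $S$ and unramified elsewhere. These are not CM.

\emph{Step 2: good dihedral places.} Let $L_0$ be the compositum of the quadratic extensions of $F_1$ that are unramified outside $\infty$, $S$, and the primes ramified in $F_1$. Take a very large prime $t$ that splits completely in the Hecke fields of $g_0$ and $h_0$. Modulo $t$, both residual images are $\GL_2(\mathbb F_t)$ \cite{Di}. The field $L_1$ cut out by $\bar\epsilon$ and the two projective representations has maximal abelian subextension $F_1(\zeta_t)$. So it is linearly disjoint from $L_0$.

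Choose a place $w_1$ of degree one and large residue characteristic that splits in $L_0$, and whose Frobenius in $L_1$ is a complex conjugation. Then $q_{w_1}\equiv-1\bmod t$, and both Frobenius traces vanish modulo $t$. Put $t_{w_1}=t$. We replace $g_0,h_0$ by congruent forms that have at $w_1$ the same depth zero supercuspidal type, of order $t$. Repeating this gives $w_2$ and $t_{w_2}$. We keep $t_{w_1}$, $t_{w_2}$, and the two residue characteristics distinct from each other and from all earlier primes.

Let $T$ consist of $w_1,w_2$ and the places above $S$. Let $g$ be any weight $2$ form with trivial central character that is unramified outside $T$ and has these types at $w_1,w_2$. We claim:
\begin{itemize}
\item[(a)] for $p\in S$, the last two hypotheses of Lemma \ref{L:small} hold;
\item[(b)] for $p\notin S$, the representation $\bar r_g$ is irreducible over $F_1(\zeta_p)$.
\end{itemize}
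Choose $i$ such that $p$ is neither $t_{w_i}$ nor the characteristic of $w_i$. Then $\bar r_g$ is irreducible at $w_i$, and its projective image has an element of order $t_{w_i}$. By Dickson's theorem, either this image is as in Lemma \ref{L:small}, with $p^a\geq t_{w_i}-1$, or $\bar r_g$ is induced from a quadratic field $L$ in which $w_i$ is inert. In the second case $L\not\subset L_0$.

For $p\in S$, the field $L$ would be unramified at $w_1$ and $w_2$, where inertia has odd order. It would thus lie in $L_0$, so the image is large. The inertia groups above $w_1$ then generate a subgroup that acts irreducibly on $r_g$ and trivially on $r$ and on $F_1(\zeta_{p^\infty})$. With \eqref{E:Gamma}, this proves (a).

If (b) fails, then $L\subset F_1(\zeta_p)$. Since $L\not\subset L_0$, the prime $p$ is unramified in $F_1$, and $L$ is ramified at every place above $p$. One such place lies outside $T$. There $\bar r_g$ is finite flat, so its projective inertia group is cyclic of order at least $p-1>2$. Such a subgroup of a dihedral group consists of rotations, and hence fixes $L$. This contradiction proves (b).

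\emph{Step 3: supercuspidal components above $S$.} For $v$ above $S$ we have $q_v\equiv-1\bmod t_v$. So the reduction modulo $t_v$ of a Steinberg parameter has a supercuspidal lift of depth zero, with inertial type of order $t_v$. Using (b), we change the components above $S$ one at a time.

We have now joined both $\Pi$ and $\Theta$ to members of one finite set $\mathcal F$. It consists of the weight $2$ forms with trivial central character that are unramified outside $T$ and have a fixed depth zero supercuspidal type, of order $t_v$, at each $v\in T$. Lemma \ref{L:large} applies to every congruence used so far, in both directions. By (a) and (b), Lemma \ref{L:large} or Lemma \ref{L:small} applies to every congruence between members of $\mathcal F$.

\emph{Step 4: $\mathcal F$ is connected by congruences.} Let $D$ be the totally definite quaternion algebra over $F_1$ whose finite ramified places are $T$. By Jacquet--Langlands, $\mathcal F$ is the set of Hecke eigensystems in a space of functions on $D^\times\backslash\widehat D^\times/\widehat F_1^\times$. These functions transform under the units of a maximal order by a character whose component at $v\in T$ has order $t_v$.

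The finite stabilizers embed in ${\rm PGL}_2(F_{1,u})$. Since $t_v>q_u+1$, their orders are prime to every $t_v$. So each double coset $z$ supports a function $\delta_z$ whose values are roots of unity of order dividing $\prod_vt_v$. The $\delta_z$ form an orthogonal basis, in which the Hecke operators have integral entries.

Suppose that $\mathcal F=\mathcal F'\sqcup\mathcal F''$, with both parts non-empty and no congruence between them. Then the orthogonal projector $e$ onto $\mathcal F'$ lies in the Hecke algebra over a ring of algebraic integers. Its diagonal entries are algebraic integers. All their conjugates lie in $[0,1]$, since every conjugate of $e$ is again an orthogonal projector. So these entries are $0$ or $1$, and $e$ is multiplication by the characteristic function of a set $Y$ of double cosets.

The entry of the Hecke operator $T_u$ between two neighbouring double cosets is a non-empty sum of at most $q_u+1$ roots of unity. Their orders have only prime factors greater than $q_u+1$, so the sum is non-zero \cite{LL}. Since $e$ commutes with $T_u$, the set $Y$ is closed under passing to neighbours. By strong approximation, $Y$ is a union of fibres of the reduced norm map to the narrow class group modulo squares.

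An eigenform in $\mathcal F'$ therefore vanishes on a whole fibre. This is a linear relation among its quadratic twists, so it has a self-twist, which contradicts (a).

Thus liftability passes from $\Theta$ to $\Pi$ over $F_1$. Since $r\otimes r_\Pi$ is irreducible over $F_1$ for $p=p_0$, solvable descent proves Theorem \ref{T:tensor}.\qed

\section{Period relations}\label{S:relations}

We now prove Theorem \ref{T:relations}. We omit tensor signs, and write
\[
R^{(j)}(B)=L(S_j,B)/L(S_j^\circ,B).
\]
If $B$ is defined over $K$, we use the base changes of $S_j$ and $S_j^\circ$. Let $R^{(j)}_i$, for $0\leq i\leq j+1$, be the constants of Proposition \ref{P:factor} for the pair $(S_{j,K},S^\circ_{j,K})$. Put $Q=R_1^{(1)}$.

Fix $n$. The argument involves finitely many characters and finitely many pairs $(A_1,A_2)$, none of which depends on the representation $\Sigma$ that we now choose. Take a large prime $N=2k+1\equiv1\bmod4$. By Theorems \ref{T:nonvanishing}-(2) and \ref{T:tensor}, there is a cuspidal $\Sigma\in\mathcal A(F)$ of rank $N$ and level $0$, a finite order twist of a self-dual representation, with the following properties.
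\begin{itemize}
\item Its positions are far enough apart for all uses of \S\,\ref{SS:factor} below. Its one-dimensional summands at infinity are $\sgn^k=1$.
\item The tensor product $M\Sigma$ belongs to $\mathcal A(F)$.
\item Every $L$-value below that involves $\Sigma$ is non-zero.
\end{itemize}
For the last point, note that each such value is a product of critical values $L(X,\Sigma)$. Here $X$ runs over the cuspidal constituents of the $S_j$, twisted by characters of $F$ or by inductions of characters of $K$. We put the unitary twists of these $X$ into $\mathcal B$.

Let $j\geq1$, and let $B$ be a character twist of $\Sigma_K$. If $j$ is even, we also allow a character twist of $\Sigma$ over $F$. Assume that $(S_{j+1},B)$ is separated. The identity $S_jM=S_{j+1}\boxplus\lambda S_{j-1}$ and its analogue for $M^\circ$ give
\[
R^{(j+1)}(B)\,R^{(j-1)}(\lambda B)=L(S_j,MB)/L(S_j^\circ,M^\circ B).
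\]
Apply Proposition \ref{P:cross}-(2) to $S_j,S_j^\circ$ and $MB,M^\circ B$. Since $L(S_j^\circ,MB)=L(M,S_j^\circ B)$, and likewise for $M^\circ$, we obtain
\begin{equation}\label{E:recursion}
R^{(j+1)}(B)\,R^{(j-1)}(\lambda B)\sim R^{(j)}(M^\circ B)\,R^{(1)}(S_j^\circ B).
\end{equation}

\subsection{The recursion over $K$}

\begin{lemma}\label{L:K}
We have $R^{(j)}_i\approx Q^{i(j+1-i)}$.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. For $j=1$, let $\eta$ be a character far out in an outer gap, at a non-central level. Then $\Ind\eta$ is a Hilbert modular form whose weights exceed those of $\Pi$ at every place. By \cite[Theorem 4.2]{Sh}, the period of $L(M,\Ind\eta)$ involves $M$ only through its weights and central character. Hence $R^{(1)}_0\approx R_2^{(1)}\approx1$.

Put $h_v=(\kappa_v-1)/2$. The positions of $S_j$ at $v$ are $jh_v,(j-2)h_v,\dots,-jh_v$. Let $0\leq i\leq j+2$. Choose a character $\eta$ whose dual point has position $(j+2-2i)h_v$ at every $v$, and whose level is as close as parity allows to that of $S_{j+1}$. The difference of levels is $0$ if the $\kappa_v$ are even. It is $\frac12$ if they are odd, in which case $h_v\geq1$. So $B=\Sigma_K\eta$ is separated from $S_{j+1}$. It has one dual point in the gap $i$, and $k$ more in each outer gap. The outer contributions cancel by Proposition \ref{P:factor}, so $R^{(j+1)}(B)\approx R_i^{(j+1)}$.

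We evaluate the other terms of \eqref{E:recursion} in the same way, after splitting $M_K^\circ$ and $S^\circ_{j,K}$ into characters. If $i=0$ or $i=j+2$, only outer gaps occur, and induction gives $R_i^{(j+1)}\approx1$.

Let $1\leq i\leq j+1$. Then $\lambda\eta$ lies in the gap $i-1$ of $S_{j-1}$. The two summands of $M^\circ\eta$ lie in the gaps $i-1$ and $i$ of $S_j$. The summands of $S_j^\circ\eta$ have dual positions $2(1+e-i)h_v$ for $0\leq e\leq j$, so exactly one of them lies in the inner gap of $M$. Thus
\[
R_i^{(j+1)}R^{(j-1)}_{i-1}\approx R^{(j)}_iR^{(j)}_{i-1}\,Q.
\]
The exponents $i(j+1-i)$ satisfy this recursion.
\end{proof}

\subsection{Proof of Theorem \ref{T:relations}-(1)}
Let $j$ be odd, and let $\chi$ be critical for $S_j$ with $L(S_j,\chi)L(S_j^\circ,\chi\nu)\neq0$. We first show that
\begin{equation}\label{E:remove}
L(S_j,\chi)/L(S_j^\circ,\chi\nu)\approx R^{(j)}(\Sigma\chi).
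\end{equation}
By Proposition \ref{P:remove} for the pair $(S_j,S_j^\circ\nu)$, the left side is
\[
\approx R^{(j)}(\Sigma\chi)\cdot L(S_j^\circ,\Sigma\chi)/L(S_j^\circ\nu,\Sigma\chi).
\]
Since $S_j^\circ\chi$ is a sum of induced characters, the second factor is a product of quotients $L(1,\Sigma_K\eta)/L(\nu_K,\Sigma_K\eta)$. By Proposition \ref{P:factor} for the rank one pair $(1,\nu_K)$, each quotient is $\approx L(\Ind\eta',1)/L(\Ind\eta',\nu)$, where $\eta'$ is a non-central character in an outer gap. By \eqref{E:Shimura}, this is $\sim G(\nu)^{-1}\approx1$. This proves \eqref{E:remove}.

By Proposition \ref{P:cross}-(2), $R^{(1)}(\Sigma\chi)$ depends only on $\chi_\infty$. So (N), \eqref{E:remove}, and \eqref{E:Shimura} give
\begin{equation}\label{E:one}
R^{(1)}(\Sigma\chi)\approx u^{\eps(\chi)}
\end{equation}
for each of the characters $\chi$ critical for $M$ that we use. Factoring the $L$-functions over $K$, we get
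\begin{equation}\label{E:Qu}
Q\approx R^{(1)}(\Sigma_K\chi_K)=R^{(1)}(\Sigma\chi)\,R^{(1)}(\Sigma\chi\omega_K)\approx u^\eps u^{-\eps}
\end{equation}
for every $\eps$.

Twisting both members of a pair by a character does not change the constants $R_i$, since the twist can be moved to $B$. By Proposition \ref{P:factor} and Lemma \ref{L:K},
\[
p(S_{n,K}\eta)/p(S^\circ_{n,K}\eta)\approx\prod_{i=1}^nQ^{i(n+1-i)}=Q^{n(n+1)(n+2)/6}.
\]
Together with \eqref{E:Qu}, this proves (1).

\subsection{Proof of Theorem \ref{T:relations}-(2)}
Let $r\geq1$. Apply \eqref{E:recursion} over $F$, with $j=2r$ and $B=\Sigma\chi$. The character $\vartheta\chi_K$ lies in one of the two middle gaps of $S_{2r,K}$. So Lemma \ref{L:K} gives
\[
R^{(2r)}(M^\circ\Sigma\chi)=R^{(2r)}(\Sigma_K\vartheta\chi_K)\approx Q^{r(r+1)}.
\]
Next, we have
\[
S_{2r}^\circ=(\lambda\omega_K)^r\boxplus\mathop{\boxplus}_{e=1}^r\Ind\big(\vartheta^{r+e}(\vartheta^c)^{r-e}\big).
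\]
After twisting by $\chi$, the inducing characters lie in outer gaps of $M_K$, so they contribute trivially to $R^{(1)}(S^\circ_{2r}\Sigma\chi)$. The first summand has sign $+$, so it contributes $u^\eps$ by \eqref{E:one}. With \eqref{E:Qu}, we obtain
\[
R^{(2r+1)}(\Sigma\chi)\,R^{(2r-1)}(\Sigma\chi\lambda)\approx(u^\eps u^{-\eps})^{r(r+1)}\,u^\eps,\qquad\eps(\chi\lambda)=-\eps.
\]
Induction on $r$, starting from \eqref{E:one}, gives
\[
R^{(2r+1)}(\Sigma\chi)\approx(u^\eps)^{(r+1)(r+2)/2}(u^{-\eps})^{r(r+1)/2}.
\]
By \eqref{E:remove}, this is assertion (2). Theorem \ref{T:relations} is proved, and with it Theorem \ref{T:main}.\qed

\end{document}
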